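\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Id}{Id}

\title{Brownian motion and a Margulis lemma for the Ricci flow}
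\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Margulis lemma holds along every Ricci flow on a closed
$n$-manifold, with no assumption on curvature or volume. At time $t$ the loops of
length at most $\eps(n)\sqrt t$ at any point generate a virtually nilpotent group
of rank at most $n$, and rank $n$ occurs only on infranilmanifolds. This gives a
version of the almost flat manifold theorem in which the age of the flow replaces
the curvature bound, and a topological restriction on collapsed Ricci flows in all
dimensions.
\end{abstract}

\section{Introduction}

Let $M$ be a connected manifold of dimension $n\ge2$ and let $(g(t))_{t\in[0,T]}$
be a complete Ricci flow on $M$, so that $\partial_t g=-2\Ric$. We assume that
\begin{equation}\label{eq:bdd}
\sup_{M\times[0,T]}|\Rm|<\infty .
\end{equation}
This is automatic if $M$ is closed, and the value of the supremum will enter none
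of our results.

For a metric $g$ on $M$, let $\Gamma_g(x,r)\subset\pi_1(M,x)$ be the subgroup
generated by the loops at $x$ of length at most $r$. The \emph{rank} of a finitely
generated virtually nilpotent group is its Hirsch length, the number of infinite
factors in a subnormal series with finite or cyclic factors. The study of collapsed
manifolds starts from the Margulis lemma. Under a lower Ricci bound it was
conjectured by Gromov, and Kapovitch and Wilking proved a statement which contains
the following.

\begin{theorem}[\cite{KW}]\label{thm:KW}
There are $\eps(n),C(n)>0$ such that if $(M,g)$ is complete and $\Ric\ge-(n-1)$,
then $\Gamma_g(x,\eps)$ has a nilpotent subgroup of index at most $C$ and rank at
most $n$. If the rank is $n$, then $M$ is homeomorphic to an infranilmanifold.
\end{theorem}

A Ricci flow can collapse at the scale $\sqrt t$. In dimension three the collapsed
part is the graph manifold part of the geometric decomposition. In higher
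dimensions Bamler's theory \cite{B3} describes the non-collapsed part and leaves
the collapsed part open. The first question about it is whether the Margulis lemma
holds there. Theorem~\ref{thm:KW} does not apply, because there is no bound
$\Ric\ge-C(n)/t$; see \cite{Max} for flows on which $\min\Ric\to-\infty$ in finite
time. We show that no such bound is needed.

\begin{theorem}\label{thm:main}
There are $\eps=\eps(n)>0$ and $C=C(n)$ with the following property. Let
$(M,g(t))_{t\in[0,T]}$ be as above, $x\in M$ and
$\Gamma:=\Gamma_{g(T)}(x,\eps\sqrt T)$.
\begin{enumerate}
\item[(i)] $\Gamma$ is virtually nilpotent. More precisely, it has a subgroup of
index at most $C$ which is nilpotent modulo a finite normal subgroup.
\item[(ii)] $\rank\Gamma\le n$.
\item[(iii)] If $\rank\Gamma=n$, then $M$ is closed, $|\Rm_{g(T)}|\le C/T$ on $M$,
and $M$ is diffeomorphic to an infranilmanifold.
\end{enumerate}
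\end{theorem}

\begin{remark}\label{rem:sharp}
Closed hyperbolic manifolds show that $\sqrt T$ is the correct scale. Every
infranilmanifold occurs in (iii). Indeed, it carries metrics with $|\Rm|\le1$ and
arbitrarily small diameter. Their Ricci flows exist for a time $c(n)$, during which
distances change by a bounded factor.
\end{remark}

\begin{remark}
In two respects we obtain less than \cite{KW} does for a fixed metric. The order of
the finite normal subgroup in (i) is not controlled, so we bound the index of a
nilpotent subgroup only when $\Gamma$ is torsion free. Also, we regard loops as
elements of $\pi_1(M)$, whereas \cite{KW} can work in the fundamental group of a
ball.
\end{remark}

Theorem~\ref{thm:main} has the following global consequences.

\begin{theorem}\label{thm:global}
There are $\eps'(n),v(n)>0$ such that the following holds for every Ricci flow
$(g(t))_{t\in[0,T]}$ on a closed connected $n$-manifold $M$.
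\begin{enumerate}
\item[(a)] Suppose $\diam(M,g(T))\le\eps'\sqrt T$. Then $\pi_1(M)$ is virtually
nilpotent and $b_1(M)\le n$. If $b_1(M)=n$, then $M$ is diffeomorphic to a torus.
If $M$ is aspherical, then it is diffeomorphic to an infranilmanifold.
\item[(b)] Suppose that all balls of radius $\sqrt T$ in $(M,g(T))$ have volume at
most $vT^{n/2}$. Then $M$ has a cover of multiplicity at most $n$ by connected open
sets whose fundamental groups have virtually nilpotent image in $\pi_1(M)$.
\end{enumerate}
\end{theorem}

By (a) and Remark~\ref{rem:sharp}, a closed aspherical manifold is diffeomorphic to
an infranilmanifold if and only if the infimum of $\diam(M,g(T))^2/T$ over its
Ricci flows is zero.

\begin{proof}[Proof of Theorem~\ref{thm:global} from Theorem~\ref{thm:main}]
(a) Loops of length at most three times the diameter generate $\pi_1(M)$. With
$\eps'=\eps/3$ we therefore have $\Gamma=\pi_1(M)$ and $b_1(M)\le\rank\Gamma\le n$.
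If $b_1(M)=n$, then $M$ is an infranilmanifold by (iii). Its fundamental group is
torsion free and maps onto $\mathbb Z^n$ with finite kernel, so $M$ is a torus. If
$M$ is aspherical, then $\Gamma$ is torsion free and its rank equals its
cohomological dimension $n$, so (iii) applies again.

(b) Guth \cite{Guth} proved that there is $c(n)>0$ such that a closed $n$-manifold
whose $r$-balls all have volume at most $cr^n$ admits a continuous map to an
$(n-1)$-dimensional simplicial complex with fibres of diameter at most $2r$. Take
$r=\eps\sqrt T/10$ and $v=c(\eps/10)^n$. The components of the preimages of the
open stars in a fine subdivision form a cover of multiplicity at most $n$ by sets
of diameter less than $3r$. A loop at $x$ in such a set is homotopic in $M$ to a
product of loops at $x$ of length at most $7r$. Now apply (i).
\end{proof}

The proof of Theorem~\ref{thm:main} starts from a known bound on Perelman's energy
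(Lemma~\ref{lem:fisher}), which we rederive from the coupling of Kuwada and
Philipowski \cite{KP}, in which two Brownian motions run at different speeds and
are compared by means of Perelman's $\LL$-distance. Their result bounds the cost of
changing the speed in terms of the dimension alone, and it holds on the non-compact
universal cover. We use the energy bound to limit how fast a Brownian motion forgets at which
point of an orbit it started: between times $\tau$ and $\tau'$ the information lost
is at most about $\frac n2\log(\tau'/\tau)$. The resulting packing estimate leads
to (i) and (ii). If the rank is $n$, information is lost at almost the maximal
rate. We show that the universal cover must then be almost Euclidean, although
no non-collapsing has been assumed.

\section{Remarks concerning related work}

Margulis lemmas under lower curvature bounds are due to Fukaya and Yamaguchi
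\cite{FY} for sectional curvature and to Kapovitch and Wilking \cite{KW} for Ricci
curvature. Breuillard, Green and Tao \cite{BGT} derived a Margulis lemma for spaces
with bounded packing from their theorem on approximate groups. Our passage from
packing to (i) is their argument. The models for (iii) are Colding's volume
convergence and torus theorems \cite{Col} and the work of Naber and Zhang
\cite{NZ}, in which maximal rank forces a covering space to be non-collapsed. These
results rest on a lower Ricci bound.

Collapsing Ricci flows with $|\Rm|\le K/t$ were studied by Lott \cite{L1} and Huang
\cite{Hu}. Under that assumption the classical Margulis lemma applies, with a
constant depending on $K$. In dimension three Bamler \cite{B1} proved that every
immortal flow on a closed manifold satisfies such a bound, with $K$ depending on
the flow, and Lott \cite{L2} recently determined the long-time behaviour on flat,
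Nil and Sol manifolds. In higher dimensions the bound fails already for a non-flat
Ricci-flat metric. Without it, Ilmanen and Knopf \cite{IK} bounded the diameter
from below by a constant when $b_1(M)>0$, and Bamler \cite{B4} showed that
non-collapsed ancient flows have finite fundamental group. We know of no earlier
Margulis lemma for the Ricci flow with a dimensional constant.

We make much use of Bamler's heat kernel estimates \cite{B2}. The metric $\sigma$
below comes from his $P^*$-parabolic neighbourhoods, and a space-time version of it
is used by Fang and Li \cite{FL}. The covering theorem in \cite[Section~9]{B2} is a
close relative of our packing estimate and could replace it in the proof of (i).
The new feature of Proposition~\ref{prop:pack} is the remainder term, on which
(iii) depends. The monotonicity of the $\LL$-transportation cost is due to Topping
\cite{Top} on closed manifolds. Its infinitesimal consequence,
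Lemma~\ref{lem:fisher}, is known and also follows from Perelman's entropy formula
\cite{Per}; see \cite[Section~5]{B2}. Fisher information of heat kernels is also
the subject of recent work of Chow and Koirala \cite{CK} and of Ge \cite{Ge}.

\section{Virtual nilpotency and the bound on the rank}\label{sec:group}

We rescale so that $T=2$, lift the flow to the universal cover $\tM$, and put
$g_\tau:=g(2-\tau)$ for $\tau\in[0,1]$. This is a backwards Ricci flow, and $g_0$
is the metric in which loops are measured. We write $d_\tau$ for its distance. The
maximum principle gives $R_{g(t)}\ge-n/(2t)$ for the scalar curvature, hence
\begin{equation}\label{eq:R}
R\ge-n/2\qquad\text{for }\tau\in[0,1].
\end{equation}
The letters $c,C$ denote positive constants depending only on $n$. Constants which
may depend on the flow are written $C_g$.

\subsection{A metric defined by Brownian motion}

Let $\nu_y^\tau=K_y(\tau,\cdot)\vol_{g_\tau}$ be the law at time $\tau$ of the
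diffusion on $\tM$ with generator $\Delta_{g_\tau}$ started at $y$ at time $0$. By
\eqref{eq:bdd} the metrics $g_\tau$ are uniformly equivalent, $\nu_y^\tau$ is a
probability measure, and
\begin{equation}\label{eq:moment}
\int d_0(y,\cdot)^2\,d\nu_y^\tau\le C_g\tau .
\end{equation}
Let $W_\tau(y,z)$ be the $L^1$-Wasserstein distance between $\nu_y^\tau$ and
$\nu_z^\tau$ with respect to $d_\tau$. We need three facts from
\cite[Sections~2--4]{B2}. The results of \cite{B2} hold for complete flows
satisfying \eqref{eq:bdd}; see \cite[Appendix~A]{B4}.
\begin{enumerate}
\item[(H1)] $W_\tau(y,z)$ is non-increasing in $\tau$, and $W_0=d_0$. (This also
follows from the coupling by parallel transport \cite{ACT}; see \cite{MT} too.)
\item[(H2)] For $\tau<\tau'$ and every Borel set $E$,
$|\nu_y^{\tau'}(E)-\nu_z^{\tau'}(E)|\le W_\tau(y,z)/\sqrt{\tau'-\tau}$.
\item[(H3)] There is a dimensional constant $H_n\ge1$ such that for all $y,\tau$
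some point $z$ satisfies $\int d_\tau(z,\cdot)^2\,d\nu_y^\tau\le H_n\tau$.
\end{enumerate}

\begin{definition}
For $y,z\in\tM$ let $\sigma(y,z):=\inf\{r\in(0,1]: W_{r^2}(y,z)\le r\}$, where
$\inf\emptyset:=1$.
\end{definition}

By (H1), $\sigma$ satisfies the triangle inequality, $\sigma\le d_0$, and for
$0<r\le1$
\begin{equation}\label{eq:sigma}
\sigma(y,z)<r\ \Rightarrow\ W_{r^2}(y,z)\le r,\qquad
\sigma(y,z)>r\ \Rightarrow\ W_{r^2}(y,z)>r .
\end{equation}
Deck transformations preserve $\sigma$. From now on $x\in\tM$ denotes a lift of the
base point, and we put $|\gamma|:=\sigma(x,\gamma x)$ for $\gamma\in\pi_1(M)$. Then
$|\gamma^{-1}|=|\gamma|$ and $|\gamma\gamma'|\le|\gamma|+|\gamma'|$. If
$|\gamma|<1$, then $d_0(x,\gamma x)\le C_g$ by \eqref{eq:moment} and
\eqref{eq:sigma}. Hence
\begin{equation}\label{eq:proper}
\{\gamma:|\gamma|<1\}\ \text{is finite}.
\end{equation}

For a probability measure $\mu=e^{-f}\vol_{g_\tau}$ consider its entropy and
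Perelman's energy,
\[
\HH(\mu):=\int f\,d\mu,\qquad \F(\mu):=\int(|\nabla f|^2+R)\,d\mu .
\]
Given $x_1,\dots,x_m\in\tM$, we write $\nu_i^\tau:=\nu_{x_i}^\tau$ and
$\mu^\tau:=\frac1m\sum_i\nu_i^\tau$, and we set
\begin{equation}\label{eq:ab}
a(\tau):=\frac n2-\frac\tau m\sum_{i=1}^m\F(\nu_i^\tau),\qquad
b(\tau):=\tau\Big(\F(\mu^\tau)+\frac n2\Big).
\end{equation}
The following packing estimate is proved in Section~\ref{sec:pack}.

\begin{proposition}\label{prop:pack}
The functions $a$ and $b$ are non-negative. Suppose that $m\ge3$, $0<r<\rho$ and
$2\rho\log m\le1$, and that $\sigma(x,x_i)<\rho$ and $\sigma(x_i,x_j)>r$ for all
$i\ne j$. Then
\begin{equation}\label{eq:pack}
\log m+\int_{r^2}^{\rho^2}\big(a(\tau)+b(\tau)\big)\frac{d\tau}\tau
\le n\log\frac\rho r+C(1+\log\log m).
\end{equation}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main} (i) and (ii)}

We use the structure theorem for approximate groups in the following form.

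\begin{theorem}[{\cite[Theorem~1.6]{BGT}}]\label{thm:BGT}
For every $k$ there is an integer $C(k)$ with the following property. Let $A$ be a
finite symmetric subset of a group, containing the identity, such that
$A^2\subset XA$ for a symmetric set $X\subset A^2$ with at most $k$ elements. Then
there are a subgroup $G^*$ and a finite normal subgroup $F^*$ of $G^*$ such that
$G^*/F^*$ is nilpotent of step at most $C(k)$ and $A$ is covered by $C(k)$ left
cosets of $G^*$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i)]
Choose $m_0=m_0(n)\ge3$ with $\log m_0>n\log4+C(1+\log\log m_0)$, where $C$ is the
constant in \eqref{eq:pack}. Put $r_0:=1/(4\log m_0)$ and
$A:=\{\gamma:|\gamma|<r_0\}$. This set is finite by \eqref{eq:proper}. Let
$X\subset A^2$ be maximal such that $|\gamma^{-1}\gamma'|>r_0/2$ for distinct
$\gamma,\gamma'\in X$. Then $A^2\subset XA$. Proposition~\ref{prop:pack} with
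$\rho=2r_0$ and $r=r_0/2$ shows that $X$ cannot contain $m_0$ elements. So
Theorem~\ref{thm:BGT} applies with the set $X\cup X^{-1}$. Let $C_1:=C(2m_0)$.

The group $\Gamma$ is generated by the finite symmetric set
$S:=\{\gamma:d_0(x,\gamma x)\le\sqrt2\,\eps\}$, which contains the identity. If
$\sqrt2\,C_1\eps<r_0$, then $S^{C_1}\subset A$. Each of the increasing sets
$S^jG^*$, $0\le j\le C_1$, then consists of at most $C_1$ cosets. Hence two
consecutive ones coincide, and they equal $\Gamma G^*$. It follows that
\[
G:=\Gamma\cap G^*
\]
has index at most $C_1$ in $\Gamma$. With $F:=G\cap F^*$, the group $G/F$ is
nilpotent of step at most $C_1$. The centralizer of $F$ in $G$ has finite index and
is a central extension of a nilpotent group, so it is nilpotent.
\end{proof}

Next we show that a group of large rank produces large packings.

\begin{lemma}\label{lem:grid}
There is $C_2=C_2(n)$ such that the following holds. Let $1\le k\le\rank\Gamma$ and
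$q\ge2$ be integers and let $C_2\eps\le r\le1/(3kq)$. Then $\Gamma$ contains $q^k$
elements with $|\gamma|<3kqr$ such that $|\gamma^{-1}\gamma'|>r$ for any two of
them.
\end{lemma}

\begin{proof}
By Schreier's lemma $G$ is generated by $G\cap S^{2C_1}$. The factors of the lower
central series of $G/F$ are generated by iterated commutators of these generators
of weight at most $C_1$. Each such commutator has norm at most $C_2\eps$, for a
suitable $C_2$. Adjoining them one at a time, starting with the highest weight, we
obtain normal subgroups
\[
F=G_0\subset G_1\subset\dots\subset G_l=G,\qquad
G_i=\langle G_{i-1},c_i\rangle,\quad |c_i|\le r .
\]
Exactly $\rank\Gamma$ of the cyclic groups $G_i/G_{i-1}$ are infinite. Choose $k$
such indices $i_1<\dots<i_k$.

Let $i$ be one of them and put $\|\gamma\|_i:=\min\{|\gamma h|:h\in G_{i-1}\}$.
This function on $G$ is symmetric and subadditive, because $G_{i-1}$ is normal. The
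sequence $\|c_i^p\|_i$, $p=0,1,\dots$, starts at $0$ and has increments at most
$r$. By \eqref{eq:proper} it eventually equals $1$. Thus for $0\le j<q$ there is
$\gamma_{i,j}\in G_i$ with
\[
|\gamma_{i,j}|=\|\gamma_{i,j}\|_i\in[3jr,3jr+r].
\]
The $q^k$ products $\gamma_{i_k,j_k}\cdots\gamma_{i_1,j_1}$ have norm less than
$3kqr$. Let $\gamma,\gamma'$ be two of them, and let $\gamma_{i,j}$ and
$\gamma_{i,j'}$ be the leftmost factors with $j\ne j'$. Then
$\gamma^{-1}\gamma'\in\gamma_{i,j}^{-1}\gamma_{i,j'}G_{i-1}$, and so
$|\gamma^{-1}\gamma'|\ge\big|\|\gamma_{i,j}\|_i-\|\gamma_{i,j'}\|_i\big|\ge2r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (ii)]
Let $m=q^{n+1}$ and $\rho=3(n+1)qr$. Fix $q=q(n)$ so large that $\log m$ exceeds
the right hand side of \eqref{eq:pack}. Then fix $r=r(n)$ with $2\rho\log m\le1$,
and take $\eps\le r/C_2$. If $\rank\Gamma>n$, Lemma~\ref{lem:grid} with $k=n+1$
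contradicts Proposition~\ref{prop:pack}.
\end{proof}

\section{Proof of Proposition~\ref{prop:pack}}\label{sec:pack}

By \eqref{eq:bdd} and Shi's estimates, all derivatives of the curvature are bounded
for $\tau\in[0,1]$. Consequently, locally uniformly in $\tau>0$, each $K_y$ has
Gaussian upper and lower bounds, and the derivatives of $\log K_y$ grow at most
polynomially (see \cite{CTY}, and the gradient estimate in \cite{EKNT} combined
with interior estimates). These properties pass to finite convex combinations. They
justify the integrations by parts below, and in particular Perelman's formulas
\cite{Per}
\begin{equation}\label{eq:perelman}
\frac d{d\tau}\HH(\mu^\tau)=\F(\mu^\tau),\qquad
\frac d{d\tau}\F(\mu^\tau)=-2\int|\Ric+\nabla^2f|^2\,d\mu^\tau
\end{equation}
for $\mu^\tau=e^{-f}\vol_{g_\tau}$, and likewise for each $\nu_i^\tau$.

For a curve $\omega:[\tau_1,\tau_2]\to\tM$ let
$\LL(\omega):=\int_{\tau_1}^{\tau_2}\sqrt\tau\,(|\dot\omega|^2+R)\,d\tau$. Let
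$L(y,\tau_1;z,\tau_2)$ be its infimum over curves from $y$ to $z$, and let
$W^\LL$ be the transportation cost with cost function $L$. Under \eqref{eq:bdd},
Kuwada and Philipowski \cite{KP} couple two Brownian motions so that
\[
2(\sqrt{s\tau_2}-\sqrt{s\tau_1})\,L(X_{s\tau_1},s\tau_1;Y_{s\tau_2},s\tau_2)
-2n(\sqrt{s\tau_2}-\sqrt{s\tau_1})^2
\]
is a supermartingale in $s$. As they deduce, the same expression with $L$ replaced
by $W^\LL$ is non-increasing along any two heat distributions. In particular, for
$0<\tau_1<\tau_2\le1$,
\[
\Theta(s):=2(\sqrt{s\tau_2}-\sqrt{s\tau_1})\,
W^\LL(\nu_y^{s\tau_1},s\tau_1;\nu_y^{s\tau_2},s\tau_2)
-2n(\sqrt{s\tau_2}-\sqrt{s\tau_1})^2
\]
is non-increasing on $(0,1]$.

\begin{lemma}\label{lem:fisher}
$\F(\nu_y^\tau)\le n/(2\tau)$.
\end{lemma}

\begin{proof}
A $g_0$-geodesic parametrized proportionally to $\sqrt\tau$ shows that
\[
(\sqrt{\tau'}-\sqrt\tau)\,L(z,\tau;z',\tau')\le C_g\big(d_0(z,z')^2+\tau'^2\big).
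\]
By \eqref{eq:moment}, $\limsup_{s\to0}\Theta(s)\le0$. Hence $\Theta(1)\le0$, that
is,
\[
W^\LL(\nu_y^{\tau_1},\tau_1;\nu_y^{\tau_2},\tau_2)\le n(\sqrt{\tau_2}-\sqrt{\tau_1}).
\]
Take $\tau_1=\tau<1$ and $\tau_2=\tau+h$. There is then a random curve $\omega$
whose endpoints have laws $\nu_y^\tau$ and $\nu_y^{\tau+h}$ and which satisfies
$\E\LL(\omega)\le nh/(2\sqrt\tau)$. Since $R$ is bounded,
$\E\int|\dot\omega|^2=O(h)$. Thus the expected length of $\omega$ is $O(h)$, and
\[
\E\int_\tau^{\tau+h}|\dot\omega|^2\le\frac{nh}{2\tau}-h\int R\,d\nu_y^\tau+o(h).
\]
For $\varphi\in C_c^\infty(\tM)$ we have
$2\varphi(\omega(\tau+h))-2\varphi(\omega(\tau))
\le\int_\tau^{\tau+h}(|\dot\omega|^2+|\nabla\varphi|^2)$.
Taking expectations, dividing by $h$ and letting $h\to0$, we obtain
\[
\int\big(2\Delta\varphi-|\nabla\varphi|^2+R\big)\,d\nu_y^\tau\le\frac n{2\tau}.
\]
Integrate the first term by parts and let $\varphi$ tend to $-\log K_y$ by means of
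cut-off functions. The left hand side tends to $\F(\nu_y^\tau)$.
\end{proof}

Lemma~\ref{lem:fisher} gives $a\ge0$, and \eqref{eq:R} gives $b\ge0$.

Let $J$ be uniformly distributed on $\{1,\dots,m\}$, and given $J$ let $Y$ have law
$\nu_J^\tau$. The mutual information of $J$ and $Y$ is
\[
I(\tau):=I(J;Y)=\HH(\mu^\tau)-\frac1m\sum_i\HH(\nu_i^\tau).
\]
(We refer to \cite{CT} for the elementary facts on information used here.) By
\eqref{eq:ab} and \eqref{eq:perelman},
\begin{equation}\label{eq:dI}
I'(\tau)=\frac{a(\tau)+b(\tau)}\tau-\frac n{2\tau}-\frac n2 .
\end{equation}
Put
\[
\tau_-:=\frac{r^2}{16H_n\log m},\qquad \tau_+:=4\rho^2(\log m)^2 ,
\]
so that $\tau_-<r^2<\rho^2<\tau_+\le1$.

\begin{lemma}\label{lem:ends}
$I(\tau_-)\ge\log m-2$ and $I(\tau_+)\le2$.
\end{lemma}

\begin{proof}
At time $\tau_-$ choose a point $z_i$ for each $\nu_i^{\tau_-}$ as in (H3). The
Wasserstein distance from $\nu_i^{\tau_-}$ to $\delta_{z_i}$ is at most $r/4$,
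while $W_{\tau_-}(x_i,x_j)>r$ by \eqref{eq:sigma} and (H1). So the balls of radius
$r/4$ around the $z_i$ are disjoint. By Chebyshev's inequality, $Y$ lies outside
the ball around $z_J$ with probability at most $1/\log m$. Fano's inequality bounds
the conditional entropy of $J$ given $Y$ by $\log2+1$, which proves the first
claim.

At time $\tau_+$, \eqref{eq:sigma} and (H2) show that the total variation distance
between $\nu_i^{\tau_+}$ and $\nu_x^{\tau_+}$ is at most
$\rho/\sqrt{\tau_+-\rho^2}\le1/\log m$. Hence we can construct $Y'$ with law
$\nu_x^{\tau_+}$, independent of $J$, such that $\P[Y\ne Y']\le1/\log m$. Let
$J':=J$ if $Y\ne Y'$ and $J':=0$ otherwise. Given $(Y',J')$, one of $J$ and $Y$ is
determined, so they are conditionally independent. Therefore
$I(J;Y)\le I(J;(Y',J'))$. Since $I(J;Y')=0$, this is at most the Shannon entropy of
$J'$, which is at most $\log2+1$.
\end{proof}

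Integrating \eqref{eq:dI} and using Lemma~\ref{lem:ends}, we find
\[
\int_{\tau_-}^{\tau_+}(a+b)\frac{d\tau}\tau
\le4-\log m+\frac n2\log\Big(64H_n(\log m)^3\,\frac{\rho^2}{r^2}\Big)+\frac n2 .
\]
As $a+b\ge0$, this implies \eqref{eq:pack}. Proposition~\ref{prop:pack} is proved.

\section{The case of maximal rank}

If $\rank\Gamma=n$, Lemma~\ref{lem:grid} produces packings which almost attain the
bound \eqref{eq:pack}, so that $a$ and $b$ are small at some scale. In
subsection~\ref{sec:stab} we show that the pointed Nash entropy
\[
\NN(\tau):=\HH(\nu_x^\tau)-\frac n2\log(4\pi e\tau)
\]
is then almost non-negative. Note that $\NN$ is invariant under parabolic
rescaling, and that it is non-increasing by \eqref{eq:perelman} and
Lemma~\ref{lem:fisher}. In subsection~\ref{sec:final} we deduce that $M$ is almost
flat.

\subsection{Almost equality in the packing estimate}\label{sec:stab}

\begin{proposition}\label{prop:stab}
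For every $\eta>0$ there is $\delta=\delta(n,\eta)\in(0,1)$ with the following
property. Let $x_1,\dots,x_m$ belong to the orbit of $x$, and suppose that
\[
4\tau_*\le\delta,\qquad \int_{\tau_*}^{4\tau_*}(a+b)\frac{d\tau}\tau\le\delta .
\]
Then $\NN(\tau_*)\ge-\eta$.
\end{proposition}

We will construct $n$ almost linear functions from the heat kernels, and use them
to compare $\nu_x^\tau$ with a measure on $\R^n$. Throughout this subsection the
hypotheses of the proposition are in force and $\delta$ is small.

We first select a time. Write $\nu_i^\tau=e^{-f_i}\vol$ and $\mu^\tau=e^{-f}\vol$,
and put
\[
E_1:=\int\Big|\Ric+\nabla^2f_i-\frac{g_\tau}{2\tau}\Big|^2d\nu_i^\tau,\qquad
E_2:=\int|\Ric+\nabla^2f|^2\,d\mu^\tau .
\]
Since the $\nu_i^\tau$ are isometric images of $\nu_x^\tau$, the quantities $E_1$,
$\F(\nu_i^\tau)$ and $\HH(\nu_i^\tau)$ do not depend on $i$. From
\eqref{eq:perelman} and $\int(R+\Delta f_i)\,d\nu_i^\tau=\F(\nu_i^\tau)$ we get
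\[
(\tau a)'=2\tau^2E_1,\qquad (b/\tau)'=-2E_2 .
\]
So $\tau a$ is non-decreasing and $b/\tau$ is non-increasing, and the hypothesis
gives $a+b\le C\delta$ on $[2\tau_*,3\tau_*]$. Integrating the two identities over
this interval, we find $\tau\in[2\tau_*,3\tau_*]$ with
$\tau^2(E_1+E_2)\le C\delta$.

We fix this time and work with the rescaled metric $g:=g_\tau/\tau$. Densities and
entropies now refer to $\vol_g$, and we omit $\tau$ from the notation. Using
\eqref{eq:R} and $\tau\le\delta$, we have
\begin{gather}
\int|\nabla f_i|^2d\nu_i\le\frac n2+C\delta,\qquad
\int|\nabla f|^2d\mu\le C\delta,\label{eq:grad}\\
\int\Big|\Ric+\nabla^2f_i-\frac g2\Big|^2d\nu_i\le C\delta,\qquad
\int|\Ric+\nabla^2f|^2d\mu\le C\delta.\label{eq:hess}
\end{gather}
Let $H:=\int f_i\,d\nu_i$. Since $\NN$ is non-increasing, it suffices to prove
\begin{equation}\label{eq:goal}
H\ge\frac n2\log(4\pi e)-\eta .
\end{equation}
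The logarithmic Sobolev and Poincar\'e inequalities of Hein and Naber
\cite[Theorem~1.10]{HN} read
\begin{equation}\label{eq:HN}
\int\psi\log\psi\,d\nu_i\le\int\frac{|\nabla\psi|^2}\psi\,d\nu_i,\qquad
\Var_{\nu_i}(\varphi)\le2\int|\nabla\varphi|^2d\nu_i ,
\end{equation}
where $\psi$ is a probability density with respect to $\nu_i$. In particular
\begin{equation}\label{eq:var}
\int(f_i-H)^2\,d\nu_i\le C .
\end{equation}
For a map $h=(h_1,\dots,h_n):\tM\to\R^n$ let
$Q_h:=(\langle\nabla h_k,\nabla h_l\rangle)_{k,l}$.

\begin{lemma}\label{lem:frame}
There are a constant $L_0$ and a compact set $\mathcal K$ of positive definite
matrices, both depending only on $n$, and indices $j_0,\dots,j_n$, such that the
functions $h_k:=f_{j_k}-f_{j_0}$ satisfy
\[
\nu_{j_0}\big(Q_h\in\mathcal K,\ |h|\le L_0\big)\ge c .
\]
\end{lemma}

\begin{proof}
Let $(J,Y)$ be as in Section~\ref{sec:pack}. Write
$p_i(y):=\P[J=i\mid Y=y]=e^{-w_i(y)}$, so that $w_i=f_i-f+\log m$, and put
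$\xi:=\nabla w_J(Y)$. By \eqref{eq:hess},
\begin{equation}\label{eq:w}
\E\Big|\nabla^2w_J(Y)-\frac g2\Big|^2\le C\delta .
\end{equation}
Differentiating $\sum_ip_i=1$ once and twice gives
\[
\E[\xi\mid Y]=0,\qquad \E[\xi\otimes\xi\mid Y]=\E[\nabla^2w_J(Y)\mid Y].
\]
Thus the conditional covariance of $\xi$ is within $C\sqrt\delta$ of $g/2$ in
$L^2(\mu)$, and $\E|\xi|^2\le C$.

We also need to control the tails of $\xi$. Let $\Lambda\ge1$, and let
$\zeta:[0,\infty)\to[0,1]$ vanish on $[0,\Lambda/2]$, equal $1$ on
$[\Lambda,\infty)$, and satisfy $|s\zeta'(s)|\le C$. For
$Z_i:=\zeta(|\nabla w_i|)\nabla w_i$ we have
$\int\langle Z_i,\nabla w_i+\nabla f\rangle\,d\nu_i=\int\dive Z_i\,d\nu_i$.
Average over $i$ and use \eqref{eq:grad}, \eqref{eq:w} and the inequalities of
Cauchy--Schwarz and Chebyshev. This gives
\[
\E\big[|\xi|^2;|\xi|>\Lambda\big]
\le C\,\E\big[|\nabla^2w_J(Y)|;|\xi|\ge\Lambda/2\big]
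+\E\big[|\xi|\,|\nabla f(Y)|\big]
\le\frac C\Lambda+C\sqrt\delta .
\]
Hence we can fix $\Lambda=\Lambda(n)$ so that, for small $\delta$, there is a set
$\Omega$ with $\mu(\Omega)\ge1/2$ on which
\[
\E[\xi\otimes\xi\mid Y=y]\ge\tfrac38\,g,\qquad
\E\big[|\xi|^2;|\xi|>\Lambda\mid Y=y\big]\le\tfrac1{64}.
\]

Let $y\in\Omega$, and let $\Pi\subset T_y\tM$ be an affine hyperplane which meets
the closed ball of radius $\Lambda$ around the origin. Given $Y=y$, the expectation
of $\dist(\xi,\Pi)^2$ is at least $3/8$, because $\xi$ has mean zero. The events
$\{|\xi|>\Lambda\}$ and $\{\dist(\xi,\Pi)<1/4\}$ contribute at most $1/16$ each.
Outside them $\dist(\xi,\Pi)^2\le4\Lambda^2$. Therefore
\begin{equation}\label{eq:plane}
\P\big[|\xi|\le\Lambda,\ \dist(\xi,\Pi)\ge\tfrac14\mid Y=y\big]
\ge\frac1{16\Lambda^2}.
\end{equation}

Now let $J_0,\dots,J_n$ be conditionally independent given $Y$, each with law
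$(p_i(Y))_i$. Put $\xi_k:=\nabla w_{J_k}(Y)$ and $h_k:=f_{J_k}-f_{J_0}$, so that
$\nabla h_k(Y)=\xi_k-\xi_0$. We apply \eqref{eq:plane} successively, with $\Pi$
containing $\xi_0,\dots,\xi_{k-1}$. With probability at least
$\frac12(16\Lambda^2)^{-n-1}$, the vectors $\nabla h_k(Y)$ have length at most
$2\Lambda$ and span a parallelepiped of volume at least $4^{-n}$. Let $\mathcal K$
be the set of Gram matrices of such vectors. Each pair $(J_k,Y)$ has the law of
$(J,Y)$, so \eqref{eq:var} gives $\E|h(Y)|^2\le C$. Hence, for $L_0=L_0(n)$ large,
the event
\[
E:=\{Q_h(Y)\in\mathcal K,\ |h(Y)|\le L_0\}
\]
satisfies $\P[E]\ge c$.

It remains to change the measure. Given $(J_0,\dots,J_n)$, the law of $Y$ is
proportional to $p_{J_1}\cdots p_{J_n}\nu_{J_0}$. Let $\Q$ be the law under which
the indices have the same distribution but $Y$ has conditional law $\nu_{J_0}$. By
the first inequality in \eqref{eq:HN}, the relative entropy of $\P$ with respect to
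$\Q$ satisfies
\[
D(\P\,\|\,\Q)\le\E|\xi_1+\dots+\xi_n|^2\le C .
\]
Since $\P[E]\log(1/\Q[E])\le D(\P\,\|\,\Q)+\log2$, we get $\Q[E]\ge c$. Now $\Q[E]$
is an average over the indices of the probability in the statement, so some choice
of indices satisfies the claim.
\end{proof}

Fix these indices, and write $\nu:=\nu_{j_0}$ and $f_*:=f_{j_0}$. Below,
$\|\cdot\|$ is the norm of $L^2(\nu)$.

\begin{lemma}\label{lem:cutoff}
Let $0<\theta<1/10$. If $\delta\le\delta(n,\theta)$, there are a smooth map
$h:\tM\to\R^n$ and a smooth function $\varphi:\tM\to[0,1]$ such that
$|Q_h-\Id|\le2\theta$ on the support of $\varphi$ and
\[
\|1-\varphi\|+\|\nabla\varphi\|+\|\varphi\nabla^2h\|\le\theta .
\]
\end{lemma}

\begin{proof}
Start with the map $h$ of Lemma~\ref{lem:frame}. On $\{|h|\le L\}$ we have
$d\nu\le e^Ld\nu_{j_k}$. Subtracting the tensors in the first inequality of
\eqref{eq:hess} for $j_k$ and $j_0$, we obtain, for every $L\ge1$,
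\begin{equation}\label{eq:hessh}
\int_{\{|h|\le2L\}}|\nabla^2h|^2\,d\nu\le Ce^{CL}\delta .
\end{equation}
Cover $\mathcal K$ by finitely many sets $\{Q:|BQB-\Id|<\theta\}$, where $B$ is
positive definite and $B^{-2}\in\mathcal K$. Replace $h$ by $Bh$ for a suitable one
of these matrices. Since $|B|+|B^{-1}|\le C$, the bound \eqref{eq:hessh} persists,
and now
\[
\nu\big(|Q_h-\Id|\le\theta,\ |h|\le CL_0\big)\ge\kappa
\]
for some $\kappa=\kappa(n,\theta)>0$.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For $L\ge CL_0$ put
$\varphi:=\chi(|Q_h-\Id|/\theta)\,\chi(|h|/L)$. On the support of $\varphi$ we have
$|\nabla h|\le C$. Hence
\[
\|\nabla\varphi\|\le\frac CL+\frac C\theta e^{CL}\sqrt\delta,\qquad
\|\varphi\nabla^2h\|\le Ce^{CL}\sqrt\delta .
\]
Since $\varphi=1$ on a set of measure at least $\kappa$, we have
$\kappa(1-\int\varphi\,d\nu)^2\le\Var_\nu(\varphi)$. Thus \eqref{eq:HN} gives
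$\|1-\varphi\|^2\le2(1+\kappa^{-1})\|\nabla\varphi\|^2$. The lemma follows by
choosing first $L$ large and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Let $h,\varphi$ be as in Lemma~\ref{lem:cutoff}, with $\delta\le\theta$. On the
support of $\varphi$ the map $h$ is a local diffeomorphism with Jacobian at most
$1+C\theta$. So the image of $\varphi^2\nu$ under $h$ has a density $p$ on $\R^n$,
of total mass $s\in[1-2\theta,1]$. By the area formula, $p(z)$ is a sum of
non-negative terms over the preimages of $z$. Keeping only one of them, we get
\begin{equation}\label{eq:area}
p\circ h\ge\frac{\varphi^2e^{-f_*}}{1+C\theta}.
\end{equation}

On the support of $\varphi$ let $V_1,\dots,V_n$ be the frame dual to
$dh_1,\dots,dh_n$. Then $|\dive V_k|\le C|\nabla^2h|$, and
$\sum_k(V_ku)^2\le(1+C\theta)|\nabla u|^2$ for every function $u$. For
$Z\in C_c^\infty(\R^n;\R^n)$, integration by parts gives
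\begin{align*}
\int_{\R^n}(\dive Z)\,p\,dz
&=\sum_k\int V_k(Z_k\circ h)\,\varphi^2\,d\nu\\
&=\sum_k\int\varphi\,(Z_k\circ h)
\big(\varphi V_kf_*-2V_k\varphi-\varphi\dive V_k\big)\,d\nu .
\end{align*}
By \eqref{eq:grad} and Lemma~\ref{lem:cutoff}, the absolute value of the right hand
side is at most $(\sqrt{n/2}+C\theta)(\int|Z|^2p\,dz)^{1/2}$. By duality,
$\sqrt p\in W^{1,2}(\R^n)$ and
\[
\int_{\R^n}\frac{|\nabla p|^2}p\,dz\le\frac n2+C\theta .
\]
The Euclidean logarithmic Sobolev inequality of Stam and Gross now yields
\[
\int_{\R^n}p\log p\,dz
\le\int_{\R^n}\frac{|\nabla p|^2}p\,dz-s\Big(n+\frac n2\log4\pi\Big)+s\log s
\le-\frac n2\log(4\pi e)+C\theta .
\]
On the other hand, \eqref{eq:area} and $\varphi^2\log\varphi^2\ge\varphi^2-1$ give
\[
\int_{\R^n}p\log p\,dz=\int\varphi^2\log(p\circ h)\,d\nu
\ge-\int\varphi^2f_*\,d\nu-C\theta\ge-sH-C\theta .
\]
In the last step we used
$|\int\varphi^2(f_*-H)\,d\nu|\le\|1-\varphi^2\|\,\|f_*-H\|$ and \eqref{eq:var}.
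Hence $sH\ge\frac n2\log(4\pi e)-C\theta$. For small $\theta$ the right hand side
is positive, and $s\le1$, so the same bound holds for $H$. This is \eqref{eq:goal}
once $C\theta\le\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} (iii)}\label{sec:final}

We return to the normalization of Section~\ref{sec:group}, and write $B_0(y,r)$ for
balls of $(\tM,g_0)$. Bamler's $\eps$-regularity theorem and lower volume bound
\cite[Sections~10 and~6]{B2}, together with the injectivity radius estimate of
\cite{CGT}, provide a dimensional constant $\eta_0>0$ with the following property.
\begin{enumerate}
\item[(H4)] If $\NN(r^2)\ge-\eta_0$ and $s=\eta_0r$, then $|\Rm_{g_\tau}|\le s^{-2}$
on $B_0(x,s)$ for $0\le\tau\le s^2$, and the injectivity radius of $(\tM,g_0)$ at
$x$ is at least $s$.
\end{enumerate}

\begin{lemma}\label{lem:reg}
There is $s_0=s_0(n)>0$ such that the following holds if $\eps$ is sufficiently
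small and $\rank\Gamma=n$. We have $|\Rm_{g_\tau}|\le s_0^{-2}$ on $B_0(x,s_0)$ for
$0\le\tau\le s_0^2$, and the normal coordinates of $g_0$ are $2$-bi-Lipschitz on
this ball. Moreover,
\begin{equation}\label{eq:compare}
|\gamma|<\rho\le c\quad\Longrightarrow\quad d_0(x,\gamma x)\le C\rho .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta=\delta(n,\eta_0)$ be given by Proposition~\ref{prop:stab}. Put $m=q^n$
and $\rho=3nqr$. The interval $[r^2,\rho^2]$ contains at least $\log_2q$
non-overlapping intervals of the form $[\tau_*,4\tau_*]$. Fix $q=q(n)$ so large
that
\[
n\log(3n)+C(1+\log\log m)\le\delta\log_2q ,
\]
with $C$ as in \eqref{eq:pack}. Then fix $r=r(n)$ so that $2\rho\log m\le1$ and
$\rho^2\le\delta$, and let $\eps\le r/C_2$. We apply Proposition~\ref{prop:pack} to
the orbit points given by Lemma~\ref{lem:grid} with $k=n$. It shows that one of the
intervals satisfies the hypotheses of Proposition~\ref{prop:stab}. Hence
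$\NN(r^2)\ge\NN(\tau_*)\ge-\eta_0$. The first two assertions follow from (H4) and
Rauch's comparison theorem.

On $B_0(x,s_0)$ the metrics $g_\tau$, $\tau\le s_0^2$, are now equivalent with a
dimensional constant. Laplacian comparison gives
$(\partial_\tau+\Delta)\,d_\tau(x,\cdot)^2\le C$ in the barrier sense on
$B_0(x,c)$. By optional stopping and Markov's inequality,
$\nu_x^{\rho^2}(B_0(x,C\rho))\ge3/4$ for $\rho\le c$. The same holds at $\gamma x$.

If $|\gamma|<\rho$, then by \eqref{eq:sigma} an optimal coupling of
$\nu_x^{\rho^2}$ and $\nu_{\gamma x}^{\rho^2}$ gives mass at least $3/4$ to pairs
at $d_{\rho^2}$-distance at most $4\rho$. So some such pair lies in
$B_0(x,C\rho)\times B_0(\gamma x,C\rho)$. For $\rho\le c$ a minimizing
$g_{\rho^2}$-geodesic between these two points stays in $B_0(x,s_0)$, and thus has
$g_0$-length at most $C\rho$. This proves \eqref{eq:compare}.
\end{proof}

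\begin{proof}[Proof of Theorem~\ref{thm:main} (iii)]
By the theorem of Gromov and Ruh \cite{Gro,Ruh} there is $\eps_{GR}(n)>0$ such that
a closed $n$-manifold with $|\Rm|\diam^2\le\eps_{GR}$ is diffeomorphic to an
infranilmanifold. Fix $s=s(n)<s_0/10$ with $4s^2\le\eps_{GR}s_0^2$. In view of
Lemma~\ref{lem:reg}, it suffices to show that for small $\eps$ every point of
$(M,g_0)$ has distance less than $s$ from the base point.

Suppose not. Lifting a minimizing geodesic of $M$, we get a unit speed geodesic
$\omega:[0,s]\to\tM$ from $x$ such that $B_0(\omega(u),u)$ misses the orbit
$O:=\Gamma x$ for every $u\le s$. Translating by $\Gamma$, we see that for all
$y\in O$ and $u\le s$ the ball $B_0(y,2u)$ contains a ball of radius $u$ disjoint
from $O$.

We use the normal coordinates at $x$. It follows that there is an integer $l=l(n)$
with the following property. If a coordinate cube contained in $B_0(x,s)$ is
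divided into $l^n$ equal subcubes, then one of them misses $O$. Indeed, either a
subcube containing the centre misses $O$, or we apply the preceding statement to a
point of $O$ in it, with $u$ a small fixed multiple of the side of the cube.

Define $\alpha>0$ by $l^{n-\alpha}=l^n-1$. After $j$ such subdivisions at most
$l^{j(n-\alpha)}$ cubes meet $O$. Hence, if $\lambda\ge1$ and $\lambda r\le cs$, a
subset of $O\cap B_0(x,\lambda r)$ with mutual $d_0$-distances greater than $r$ has
at most $C\lambda^{n-\alpha}$ elements.

On the other hand, Lemma~\ref{lem:grid} with $k=n$, together with $\sigma\le d_0$
and \eqref{eq:compare}, gives such a subset with $q^n$ elements and $\lambda=Cq$,
provided that $C_2\eps\le r\le c/q$. Thus $q^n\le Cq^{n-\alpha}$. Choosing first
$q$ large, then $r$ and finally $\eps$ small, all depending only on $n$, we reach a
contradiction.
\end{proof}

\end{document}
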